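\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title[Weak--strong uniqueness for Calder\'on's problem]
{Weak--strong uniqueness for Calder\'on's problem at every H\"older exponent}
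\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge3$, we prove that a uniformly elliptic scalar conductivity in $W^{1,3}$, and hence any such conductivity in $W^{1,n}$, is determined by its Dirichlet-to-Neumann map among all H\"older continuous conductivities, however small their exponent.
A logarithmic modulus of continuity for the competitor is already enough.
Consequently, no H\"older continuous scalar inhomogeneity is invisible, and uniqueness is generic at every H\"older exponent.
The proof uses an \emph{averaged determinant method}.
It rests on an inequality of Szeg\H{o} type, valid for all bounded measurable conductivities, through which the boundary data force regularity on the competitor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain.
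By a conductivity we mean a measurable function $\gamma:\Omega\to\R$ with
\begin{equation}\label{eq:ell}
0<\gamma_{\min}\le\gamma\le\gamma_{\max}<\infty .
\end{equation}
Each $f\in H^{1/2}(\partial\Omega)$ is the trace of exactly one solution $u\in H^1(\Omega)$ of $\dv(\gamma\nabla u)=0$.
The Dirichlet-to-Neumann map is given by
\[
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega).
\]
Calder\'on \cite{Ca} asked whether $\Lambda_\gamma$ determines $\gamma$.

Under \eqref{eq:ell} alone the answer is negative \cite{OAI,CJLT2}.
The general uniqueness theorems in the literature require \emph{both} conductivities under comparison to have a large fraction of a derivative.
They leave open whether the measurements of a smooth body can also be produced by a rough one.
To our knowledge, for $\gamma\in C^{0,\alpha}$ with small $\alpha$, it was not even known whether $\Lambda_\gamma=\Lambda_1$ implies $\gamma=1$.
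Our main theorem answers this question for every H\"older exponent and every $W^{1,3}$ background.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $\gamma_1,\gamma_2$ satisfy \eqref{eq:ell}.
Assume that $\gamma_1\in W^{1,3}(\Omega)$ and that $\gamma_2$ has one of the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\gamma_2\in C(\overline\Omega)\cap H^s(\Omega)$ for some $s>0$. This holds whenever $\gamma_2\in C^{0,\alpha}(\overline\Omega)$ for some $\alpha>0$.
\item $|\gamma_2(x)-\gamma_2(y)|\le C\big(\log(e+|x-y|^{-1})\big)^{-\vartheta}$ on $\overline\Omega$ for some $\vartheta>1$.
\item $\gamma_2\in H^s(\Omega)$ for some $s>s_0$, where $s_0\in[1/2,1)$ depends only on $n,\gamma_{\min},\gamma_{\max}$.
\end{enumerate}
Then $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ implies $\gamma_1=\gamma_2$ almost everywhere.
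\end{theorem}

Since $W^{1,n}(\Omega)\subset W^{1,3}(\Omega)$, the theorem applies to every $\gamma_1$ in the scale-critical class of \cite{Ha,CJLT1}.

\begin{corollary}\label{cor}
Let $n$ and $\Omega$ be as above, and let $0<\alpha<1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A conductivity $\gamma\in C^{0,\alpha}(\overline\Omega)$ with $\Lambda_\gamma=\Lambda_1$ is identically one.
\item Let $\mathcal X_\alpha$ consist of the positive functions in the closure of $C^\infty(\overline\Omega)$ in $C^{0,\alpha}(\overline\Omega)$.
The members of $\mathcal X_\alpha$ that share their Dirichlet-to-Neumann map with no other H\"older conductivity, of any exponent, form a dense $G_\delta$ subset of $\mathcal X_\alpha$.
\end{enumerate}
\end{corollary}

\begin{remark}
The hypotheses are not symmetric.
We do not decide whether two conductivities that are both only H\"older continuous, with a small exponent, can have equal data.
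Nor do we treat competitors that satisfy only \eqref{eq:ell}.
\end{remark}

\subsection{Historical development}
In the plane, \eqref{eq:ell} suffices for uniqueness, by the theorem of Astala and P\"aiv\"arinta \cite{AP}.
For $n\ge3$, Sylvester and Uhlmann \cite{SU} treated smooth conductivities by means of complex geometrical optics (CGO) solutions.
After a series of improvements, Haberman and Tataru \cite{HT} reached $C^1$, and Caro and Rogers \cite{CR} reached the Lipschitz class.
The class $W^{1,n}$ is due to Haberman \cite{Ha} for $n=3,4$.
Chen, Jiang, Liu and Tao \cite{CJLT1} obtained it for all $n\ge4$ by their averaged trace norm method, which is the starting point of the present work.
They then proved the following result, which we use in the last step of our argument.

\begin{theorem}[{\cite[Theorem~1.4]{CJLT2}}]\label{thm:H1}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded Lipschitz domain.
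Two conductivities in $W^{1,2}(\Omega)$ that satisfy \eqref{eq:ell} and have the same Dirichlet-to-Neumann map agree almost everywhere.
\end{theorem}

Below one derivative, Liu \cite{Liu} proved uniqueness within $C^{0,\alpha}$ for $n=3$ and $\alpha>0.8146\ldots$.
Uniqueness within $W^{s,p}$ for $s-n/p>\sqrt3-1$ is proved in \cite{CJLT2}, where the H\"older range $\alpha>11/16$ is also announced for $n=3$.
In the opposite direction, bounded measurable counterexamples were found in \cite{OAI} for $n=3$, and counterexamples in $W^{s,p}$ with $sp<1/2$ in \cite{CJLT2} for all $n\ge3$.
Singular anisotropic conductivities with the data of a constant go back to \cite{GLU}.

\subsection{The averaged determinant method}
The higher-dimensional proofs above construct CGO solutions for both conductivities.
We construct none for $\gamma_2$.
Instead we show that its boundary data force it to belong to $W^{1,2}$.

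Write $\gamma=e^{2h}$ and
\[
\omega_p(h,t)=\sup_{|y|\le t}\|h(\cdot+y)-h\|_{L^p}.
\]
To a direction $a\in\mathbb S^{n-1}$ and a scale $\tau$ we attach a Fredholm determinant $\cD_h(a,\tau)$ that depends only on the boundary data.
Let $\E_a$ denote the mean over $a$.
The argument has three parts.

\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{An upper bound without regularity.}
For every bounded, compactly supported $h$ and $2<p<3$,
\[
\E_a\log|\cD_h(a,\tau)|\le-c\,\tau^{n-2}\int_{|k|\le\tau}|k|^2|\widehat h(k)|^2\,dk+C\tau^n\omega_p(h,1/\tau)^p .
\]
Small singular values of the conjugated operator obstruct the CGO construction.
They can only decrease a determinant, so they do no harm here.

\item \textbf{A lower bound for the regular conductivity.}
If $h\in W^{1,3}$, there are on average $O(\tau^{n-3})$ small singular values.
After a perturbation common to both conductivities, each is at least $e^{-C\tau}$.
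The mean logarithm of the perturbed determinant is therefore at least $-C\tau^{n-2}$.

\item \textbf{A differential inequality.}
Because $p>2$, the error in (i) is superquadratic in $h$.
Comparing (i) with (ii) at all scales gives a differential inequality for the Fourier tail of $h_2$, which yields $h_2\in H^1$.
\end{enumerate}

Several ingredients come from earlier work.
Averaging over directions was introduced in \cite{HT,Ha}, and the idea of counting exceptional singular directions by a Schatten norm is from \cite{CJLT1}.
The mollified Liouville substitution is that of \cite{PPU,CJLT2}, and an angular average related to Lemma~\ref{lem:quad} appears in \cite{Liu}.
Determinants of Faddeev's integral equation \cite{Fa} are classical for regular potentials \cite{HN}.
Deducing regularity from a determinant is modelled on the one-dimensional sum rules of \cite{DK,KS,KVZ}; see also the planar Plancherel theorem in \cite{NRT}.
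Lifting small singular values by a small perturbation is familiar from nonselfadjoint spectral theory \cite{HS}.

\subsection{Organization of the paper}
Section~\ref{sec:red} defines the determinant and states the comparison inequality on which the proof rests.
Section~\ref{sec:exp} expands the determinant to second order for a fixed direction.
Section~\ref{sec:av} averages the expansion and proves the comparison inequality.
Section~\ref{sec:end} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor}.
Appendix~\ref{app} proves the averaged Schatten estimate used in Section~\ref{sec:av}.

\section{Reduction and the comparison inequality}\label{sec:red}

We write $B_t$ for the ball of radius $t$ about the origin, $D=-i\nabla$, and $e_\zeta(x)=e^{\zeta\cdot x}$.
The Fourier transform is unitary, and $\langle u,v\rangle=\int u\cdot v$ is bilinear.
The Schatten classes are denoted by $\Sp_p$.
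For a bounded operator $Q$, the number $s_j(Q)$ is its distance in norm to the operators of rank less than $j$.

\subsection{Reduction to compactly supported logarithms}
After a translation and a dilation, $\overline\Omega\subset B_{1/2}$.
Put $\kappa=\frac12\max\{|\log\gamma_{\min}|,|\log\gamma_{\max}|\}$.

\begin{lemma}\label{lem:ext}
Let $\gamma_1,\gamma_2$ be as in Theorem~\ref{thm:main}, with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$.
Then the functions $\frac12\log\gamma_j$ have real extensions $h_j$ to $\R^n$ such that
\begin{equation}\label{eq:model}
|h_j|\le\kappa,\qquad \operatorname{supp}h_j\subset B_1,\qquad h_1=h_2\text{ outside }\Omega,\qquad \Lambda_{e^{2h_1}}=\Lambda_{e^{2h_2}}\text{ on }\partial\Omega .
\end{equation}
Moreover, $h_1\in W^{1,3}(\R^n)$, and $h_2$ has on $\R^n$ the property \textup{(a)}, \textup{(b)} or \textup{(c)} assumed of $\gamma_2$.
\end{lemma}

\begin{proof}
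We may take $s<1/2$ in case (a) and $1/2<s\le1$ in case (c).
In all cases both conductivities have traces.
For almost every $x\in\partial\Omega$, the mean of $|\gamma_j-\operatorname{tr}\gamma_j(x)|$ over $\Omega\cap(x+B_t)$ tends to zero with $t$.

To see that the traces agree, we follow \cite[Proposition~2.7]{CJLT2}.
Fix such a point $x$, let $x_t$ lie on the axis of an exterior cone at distance $t$ from $x$, and put $v=|\cdot-x_t|^{2-n}$.
Since $v$ is harmonic in $\Omega$, Cauchy--Schwarz and Dirichlet's principle give
\[
\frac{\big(\int_\Omega|\nabla v|^2\big)^2}{\int_\Omega\gamma_j^{-1}|\nabla v|^2}\le\langle\Lambda_{\gamma_j}v,v\rangle\le\int_\Omega\gamma_j|\nabla v|^2 .
\]
The probability density $|\nabla v(y)|^2/\int_\Omega|\nabla v|^2$ is at most $Ct^{n-2}(t+|y-x|)^{2-2n}$.
Hence $\langle\Lambda_{\gamma_j}v,v\rangle/\int_\Omega|\nabla v|^2\to\operatorname{tr}\gamma_j(x)$.

Let $\phi\in W^{2/3,3}(\partial\Omega)$ be the common trace of $\frac12\log\gamma_j$.
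Form its Whitney extension by gluing local averages of $\phi$ with a partition of unity on $\R^n\setminus\partial\Omega$.
Multiply by a cutoff with values in $[0,1]$ that is supported in $B_1$ and equals one on $B_{1/2}$.
The result $h_0$ belongs to $W^{1,3}(\R^n)$ and has trace $\phi$ \cite{JW}.
By construction $|h_0|\le\kappa$, and $h_0$ inherits any concave modulus of continuity of $\phi$, up to a constant.

Set $h_j=h_0$ outside $\Omega$.
The function $(h_1-h_0)|_\Omega$ has zero trace, so $h_1\in W^{1,3}(\R^n)$.
Extension by zero preserves $H^s$ if $s<1/2$, and also if $1/2<s\le1$ and the trace vanishes \cite[Chapter~3]{McL}.
Thus $h_2\in H^s(\R^n)$ in cases (a) and (c).
In cases (a) and (b), the two continuous pieces of $h_2$ match on $\partial\Omega$, so the modulus of continuity is preserved as well.
\end{proof}

\subsection{The determinant and the comparison inequality}
Let $h$ be any real measurable function supported in $B_1$ with $|h|\le\kappa$.
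Put $\gamma=e^{2h}$ and let $\tau\ge2$.
Unless stated otherwise, constants $c,C>0$ depend only on $n$, $\kappa$ and the exponent $p$ when one is present.

Fix an even $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\int\varphi=1$, and set
\[
\ell=\tau^n\varphi(\tau\,\cdot)*h,\qquad g=h-\ell,\qquad F=\tau^{-1}\nabla\ell,\qquad\eps=|g|+|F|.
\]
These functions are supported in $B_{3/2}$, and
\begin{equation}\label{eq:eps}
\|\eps\|_\infty\le C,\qquad\|\eps\|_p\le C\omega_p(h,1/\tau).
\end{equation}
Let $Ju=(\nabla u,\tau u)$, and let $J^t$ be the transpose of $J$.
The mollified Liouville substitution gives
\begin{equation}\label{eq:L}
L:=-e^{-\ell}\dv\gamma\nabla e^{-\ell}=-\Delta+J^tMJ .
\end{equation}
The matrix $M$ and its linear part $M'$ are
\[
M=\begin{pmatrix}(e^{2g}-1)I&-e^{2g}F\\-e^{2g}F^\top&e^{2g}|F|^2\end{pmatrix},\qquad
M'=\begin{pmatrix}2gI&-F\\-F^\top&0\end{pmatrix}.
\]
They satisfy $|M|+|M'|\le C\eps$ and $|M-M'|\le C\eps^2$.

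Let $B=B_2$ and $\cH=L^2(B;\mathbb C^{n+1})$.
For an operator $P$ acting on scalar functions on $\R^n$, write $[P]=\mathbf 1_BJPJ^t\mathbf 1_B$ for the associated operator on $\cH$.
Put $\cG=[(-\Delta)^{-1}]$.
Multiplication by $e^{\pm\ell}$ on $\dot H^1(\R^n)$ has norm at most $C\tau$, and so does $\mathbf 1_BJ:\dot H^1\to\cH$.
Thus $L:\dot H^1\to\dot H^{-1}$ is invertible, and the resolvent identity gives
\begin{equation}\label{eq:T}
(I+\cG M)^{-1}=I-[L^{-1}]M,\qquad\|(I+\cG M)^{-1}\|\le C\tau^4 .
\end{equation}
Define $\cT=M(I+\cG M)^{-1}$.

For $\rho\in\R^n$, let $d_\rho(\xi)=|\xi|^2-|\rho|^2-2i\rho\cdot\xi$.
Its reciprocal is locally integrable.
Faddeev's Green operator is $G_\rho=e_\rho\,d_\rho(D)^{-1}e_{-\rho}$.
If $\rho=sa$ with $|a|=1$, the Fourier transform of its convolution kernel along $a^\perp$ is
\[
\frac1{2\pi i}\int_{\re z=s}\frac{e^{z\,a\cdot x}}{|k|^2-z^2}\,dz,\qquad k\in a^\perp .
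\]
Moving the contour to $\re z=0$ leaves the residue $-e^{|k|a\cdot x}/(2|k|)$ when $|k|<s$.
Let $\sigma_a$ be the uniform probability measure on the unit sphere of $a^\perp$, and let $c_n=\frac12(2\pi)^{1-n}|\mathbb S^{n-2}|$.
We obtain $[G_{sa}]=\cG+\cF_s$, where
\begin{equation}\label{eq:F}
\cF_s\phi=-c_n\int_0^st^{n-3}\int\langle\phi,Je_{-t(a+ib)}\rangle\,Je_{t(a+ib)}\,d\sigma_a(b)\,dt .
\end{equation}
We abbreviate $\cF=\cF_\tau$. Formula \eqref{eq:F} shows that $\|\cF\|_{\Sp_1}\le e^{C\tau}$.

\begin{definition}
The \emph{determinant} and the \emph{truncated energy} of $h$ are
\begin{align*}
\cD_h(a,\tau)&=\det(I+\cF\cT),\\
S_h(\tau)&=c_n\int_0^\tau s^{n-3}\int\Big(1-\frac{|k|^2}{4s^2}\Big)_+^{(n-2)/2}|k|^2|\widehat h(k)|^2\,dk\,ds .
\end{align*}
\end{definition}

It is immediate that
\begin{equation}\label{eq:S}
c\,\tau^{n-2}\int_{|k|\le\tau}|k|^2|\widehat h|^2\,dk\le S_h(\tau)\le C\tau^{n-2}\int|k|^2|\widehat h|^2\,dk .
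\end{equation}
An index $j$ will mark the objects built from $h_j$.

\begin{lemma}\label{lem:Z}
If $h_1,h_2$ satisfy \eqref{eq:model}, then $\cD_{h_1}=\cD_{h_2}$.
Moreover, for each $a$, $\tau$ and $0<\eta\le1/2$ there is a finite-rank operator $Z$ on $\cH$ such that
\begin{gather*}
\det(I+\cF\cT_1+Z)=\det(I+\cF\cT_2+Z),\\
\|Z\|_{\Sp_1}\le\eta e^{C\tau},\qquad\|(I+\cF\cT_1+Z)^{-1}\|\le\eta^{-1}e^{C\tau}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $u,v$ be harmonic on $\R^n$, and put $w_j=u-L_j^{-1}J^tM_jJu$.
Then $L_jw_j=0$, and $\cT_jJu=M_jJw_j$ by \eqref{eq:T}.
Since $J^tM_jJw_j=\Delta w_j$,
\[
\langle\cT_jJu,Jv\rangle=\int_{\partial B}(v\,\partial_\nu w_j-w_j\,\partial_\nu v).
\]
The function $e^{-\ell_j}w_j$ is the unique solution in $u+\dot H^1(\R^n)$ of the conductivity equation for $e^{2h_j}$.
Take this solution for $j=1$, and replace it inside $\Omega$ by the $\gamma_2$-solution with the same trace.
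By \eqref{eq:model}, the result is the solution for $j=2$.
Hence $w_1=w_2$ near $\partial B$, and the pairing above does not depend on $j$.

Let $\cH_0$ be the closure in $\cH$ of the vectors $Ju$ with $u$ harmonic on $\R^n$.
By \eqref{eq:F}, the range of $\cF\cT_j$ lies in $\cH_0$, and $\Sigma=\cF\cT_j|_{\cH_0}$ is independent of $j$.
So both determinants $\cD_{h_j}$ equal $\det(I+\Sigma)$.

As $I+\Sigma$ has index zero, we can write $I+\Sigma=U|I+\Sigma|$ with $U$ unitary on $\cH_0$.
Let $Z=U(\eta-|I+\Sigma|)_+$ on $\cH_0$ and $Z=0$ on $\cH_0^\perp$.
On the spectral subspace where $|I+\Sigma|<\eta$ we have $\|\Sigma\phi\|\ge\|\phi\|/2$.
Thus $\operatorname{rank}Z\le4\|\Sigma\|_{\Sp_2}^2\le e^{C\tau}$, while $\|Z\|\le\eta$.
With respect to $\cH_0\oplus\cH_0^\perp$, the operator $I+\cF\cT_j+Z$ is triangular.
Its diagonal entries are $U\max\{|I+\Sigma|,\eta\}$ and $I$, and its remaining entry has norm at most $e^{C\tau}$.
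The assertions follow.
\end{proof}

The next proposition is the main estimate of the paper.
It assumes no regularity, and is proved in Section~\ref{sec:av}.

\begin{proposition}\label{prop:comp}
Let $h_1,h_2$ satisfy \eqref{eq:model}, and let $2<p<3$.
For all $\tau\ge2$,
\[
S_{h_2}(\tau)\le S_{h_1}(\tau)+C\tau^n\sum_{j=1}^2\omega_p(h_j,1/\tau)^p+C\tau^{n+1}\omega_3(h_1,1/\tau)^3+C\tau .
\]
\end{proposition}

\section{Factorization and second-order expansion}\label{sec:exp}

This section concerns a single function $h$ and a fixed direction $a$.
We use the Kato--Seiler--Simon and Cwikel inequalities \cite[Theorems~4.1 and~4.2]{Si}:
\begin{align}
\|f(x)m(D)\|_{\Sp_p}&\le C\|f\|_p\|m\|_p\qquad(2\le p<\infty),\label{eq:KSS}\\
s_j\big(f(x)|D|^{-1}\big)&\le Cj^{-1/n}\|f\|_n .\label{eq:Cw}
\end{align}

\subsection{Removal of the short-range interaction}
The operator $\cF$ is exponentially large.
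We first rewrite $\cD_h$ in terms of operators from which this growth has been conjugated away.

Let $\mu=R\tau$, with $R\ge2$ to be chosen, and let $r(z)=\mu^2e^{-z/\mu^2}$.
For $|\rho|\le2\tau$, put
\[
J_\rho u=(\nabla u+\rho u,\tau u),\qquad L_\rho=e_{-\rho}Le_\rho=d_\rho(D)+J_{-\rho}^tMJ_\rho .
\]
Since $g$ and $F$ are bounded, there is $\theta\in(0,1]$, depending only on $\kappa$, such that
\[
\re\langle L_\rho u,\bar u\rangle\ge\theta\|\nabla u\|_2^2-C\tau^2\|u\|_2^2 .
\]
We also have
\[
\theta|\xi|^2+r(|\xi|^2)\ge\tfrac\theta4(|\xi|^2+\mu^2),\qquad|r(d_\rho(\xi))-r(|\xi|^2)|\le C\tau\mu,
\]
with $C$ independent of $R$.
We may therefore fix $R=R(n,\kappa)$ so that
\begin{equation}\label{eq:coer}
\re\big\langle\big(L_\rho+r(d_\rho(D))\big)u,\bar u\big\rangle\ge c\|Ju\|_2^2,\qquad
\re\big(d_\rho+r(d_\rho)\big)\ge c(|\xi|^2+\tau^2).
\end{equation}

Define operators on $\cH$ by
\[
\Gamma_\rho=\mathbf 1_BJ_\rho\big(d_\rho+r(d_\rho)\big)^{-1}(D)J_{-\rho}^t\mathbf 1_B,\qquad
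\mathcal R_\rho=\mathbf 1_BJ_\rho\big(L_\rho+r(d_\rho(D))\big)^{-1}J_{-\rho}^t\mathbf 1_B .
\]
Both have norm at most $C$ by \eqref{eq:coer}.
By Mikhlin's theorem, $\Gamma_\rho$ also has norm at most $C$ on $L^3$ and on $L^{3/2}$.
The symbol $(\zeta\cdot\zeta+r(\zeta\cdot\zeta))^{-1}$ is holomorphic and bounded for $|\operatorname{Im}\zeta|<2\tau$.
A shift of contour therefore gives $\Gamma_\rho=e_{-\rho}\Gamma_0e_\rho$ for $|\rho|\le\tau$.

From now on $\rho\in\{0,\tau a\}$.
The resolvent identity gives $(I+\Gamma_\rho M)^{-1}=I-\mathcal R_\rho M$.
Set $N_\rho=M(I+\Gamma_\rho M)^{-1}$.
Then
\begin{equation}\label{eq:N}
N_\rho=e_{-\rho}N_0e_\rho=M-M\mathcal R_\rho M=M-M\Gamma_\rho M+M\Gamma_\rho N_\rho\Gamma_\rho M .
\end{equation}
In particular, there are operators $Q_1,Q_2$ on $\cH$ of norm at most $C$ with
\begin{equation}\label{eq:Nfac}
N_\rho=\eps^{1/2}Q_1\eps^{1/2},\qquad N_\rho-M'=\eps Q_2\eps .
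\end{equation}

Let $\beta_\rho$ be the principal square root of $d_\rho^{-1}-(d_\rho+r(d_\rho))^{-1}$.
By \eqref{eq:coer},
\begin{equation}\label{eq:m}
(|\xi|+\tau)|\beta_\rho(\xi)|\le Cm_\rho(\xi),\qquad m_\rho=\tau|d_\rho|^{-1/2}e^{-|\xi|^2/(2\mu^2)} .
\end{equation}
The set $\{|d_a|\le\delta\}$ has volume at most $C\delta^2$ for $\delta\le1/2$. Hence
\begin{equation}\label{eq:mp}
\|m_{\tau a}\|_p^p\le C\tau^n\quad(2\le p\le3),\qquad\|m_0\|_p^p\le C\tau^n\quad(2\le p<3).
\end{equation}
Introduce the Hilbert--Schmidt operators
\[
X_\rho=\mathbf 1_BJ_\rho\beta_\rho(D):L^2(\R^n)\to\cH,\qquad Y_\rho=\beta_\rho(D)J_{-\rho}^t\mathbf 1_B:\cH\to L^2(\R^n),
\]
and the trace class operators
\[
K_\rho=Y_\rho N_\rho X_\rho,\qquad A_\rho=Y_\rho M'X_\rho,\qquad\cB_\rho=e_\rho X_\rho Y_\rho e_{-\rho}=[G_\rho]-\Gamma_0 .
\]
For $p$ in the ranges of \eqref{eq:mp}, H\"older's inequality for Schatten norms, \eqref{eq:Nfac} and \eqref{eq:KSS} give
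\begin{equation}\label{eq:KA}
\|K_\rho-A_\rho\|_{\Sp_{p/2}}^{p/2}\le C\big(\|Y_\rho\eps\|_{\Sp_p}\|\eps X_\rho\|_{\Sp_p}\big)^{p/2}\le C\tau^n\|\eps\|_p^p .
\end{equation}

We have $\cB_0=\cG-\Gamma_0$ and $\cB_{\tau a}=\cB_0+\cF$.
Thus $I+\cB_0N_0=(I+\cG M)(I+\Gamma_0M)^{-1}$.
This operator and its inverse have norm at most $C\tau^4$, and
\begin{equation}\label{eq:fact}
\cT(I+\cB_0N_0)=N_0,\qquad(I+\cF\cT)(I+\cB_0N_0)=I+\cB_{\tau a}N_0 .
\end{equation}
Taking determinants, we find $\cD_h(a,\tau)=\det(I+K_{\tau a})/\det(I+K_0)$.

\subsection{Determinants with few exceptional directions}
The operators $K_\rho$ need not be small in norm.
The next lemma replaces the logarithmic series.
Its upper bound requires no information about the inverse.

\begin{lemma}\label{lem:det}
Let $K,A$ be trace class operators on a Hilbert space, and let $2\le p\le3$. Put
\[
\mathfrak e=\|A\|_{\Sp_p}^p+\|K-A\|_{\Sp_{p/2}}^{p/2},\qquad
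\mathfrak r(K,A)=\log|\det(I+K)|-\re\big(\Tr K-\tfrac12\Tr A^2\big).
\]
Then $\mathfrak r(K,A)\le C\mathfrak e$, with an absolute constant $C$.
If $I+K$ is invertible, then also
\[
\mathfrak r(K,A)\ge-C\mathfrak e-\sum_{1\le j\le C\mathfrak e}\log^+s_j\big((I+K)^{-1}\big).
\]
\end{lemma}

\begin{proof}
Put $W=K-A$.
Split the singular value decompositions as $A=A'+A''$ and $W=W'+W''$, where the doubly primed parts contain the singular values larger than $1/4$.
Each of the quantities
\[
\operatorname{rank}A'',\quad\operatorname{rank}W'',\quad\|A''\|_{\Sp_1},\quad\|A''\|_{\Sp_2}^2,\quad\|W''\|_{\Sp_1},\quad\|A'\|_{\Sp_3}^3,\quad\|W'\|_{\Sp_q}^q\ \ (q\ge\tfrac32)
\]
is at most $C\mathfrak e$.
The operator $K'=A'+W'$ has norm at most $1/2$, so
\[
\log|\det(I+K')|=\re\big(\Tr K'-\tfrac12\Tr K'^2\big)+O\big(\|K'\|_{\Sp_3}^3\big).
\]
Here $\|K'\|_{\Sp_3}^3$ and $\Tr K'-\Tr K$ are $O(\mathfrak e)$.
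Using $|\Tr A'W'|\le\|A'\|_{\Sp_3}\|W'\|_{\Sp_{3/2}}$, we also get
\[
\Tr K'^2-\Tr A^2=2\Tr A'W'+\Tr W'^2-2\Tr A'A''-\Tr A''^2=O(\mathfrak e).
\]

Now $I+K=(I+K')(I+Q)$ with $Q=(I+K')^{-1}(A''+W'')$.
Hence
\[
\mathfrak r(K,A)=\log|\det(I+Q)|+O(\mathfrak e).
\]
The upper bound follows from $\log|\det(I+Q)|\le\|Q\|_{\Sp_1}\le C\mathfrak e$.
For the lower bound, compute $\det(I+Q)$ on the invariant subspace $\operatorname{ran}Q$, whose dimension is at most $C\mathfrak e$.
On this subspace the inverse of $I+Q$ is the restriction of $(I+K)^{-1}(I+K')$.
Its $j$th singular value is thus at most $\frac32s_j((I+K)^{-1})$.
\end{proof}

For $\rho=0$, positivity of the conductivity operator controls the inverse.

\begin{lemma}\label{lem:zero}
For $2<p<3$ we have $|\mathfrak r(K_0,A_0)|\le C\tau^n\|\eps\|_p^p$.
\end{lemma}

\begin{proof}
Write $\beta_0=\chi/|\xi|$, where $0\le\chi\le1$.
The last diagonal entry of $M'$ vanishes, so every term of $A_0$ contains at least one bounded factor $\nabla\beta_0(D)$.
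Applying \eqref{eq:KSS} to the other two factors and using \eqref{eq:KA}, we obtain $\mathfrak e\le C\tau^n\|\eps\|_p^p$.

By \eqref{eq:fact}, $(I+K_0)^{-1}=I-Y_0\cT X_0$.
By \eqref{eq:L} and \eqref{eq:T},
\[
J^t\cT J=(L+\Delta)-(L+\Delta)L^{-1}(L+\Delta)=-\Delta-\Delta L^{-1}\Delta .
\]
Therefore
\[
(I+K_0)^{-1}=I-\chi(D)^2+\chi(D)\,|D|L^{-1}|D|\,\chi(D).
\]
Ellipticity of $\gamma$ gives $0\le|D|L^{-1}|D|\le CUU^*$, where $U=|D|e^\ell|D|^{-1}$.
Since
\[
\nabla e^\ell|D|^{-1}=e^\ell\nabla|D|^{-1}+\tau e^\ell F|D|^{-1},
\]
inequality \eqref{eq:Cw} shows that $s_j(U)\le C+C(\lambda/j)^{1/n}$, with $\lambda=\tau^n\|F\|_n^n\le C\tau^n\|\eps\|_p^p$.
Consequently,
\[
\sum_{j\le C\mathfrak e}\log^+s_j\big((I+K_0)^{-1}\big)\le C\mathfrak e+\sum_{1\le j\le\lambda}\log(\lambda/j)\le C\mathfrak e+\lambda .
\]
Lemma~\ref{lem:det} completes the proof.
\end{proof}

\subsection{The expansion for a fixed direction}
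For $0\le s\le\tau$ and $2\le q\le3$, define
\begin{equation}\label{eq:Phi}
\Phi_a(s)=\Tr\big(\cF_s(M-M'\cG M')\big)-\tfrac12\Tr(\cF_sM')^2,\qquad
\Xi_q(a)=\|A_{\tau a}\|_{\Sp_q}^q+\tau^n\|\eps\|_q^q .
\end{equation}
The operators $J$, $M$ and $M'$ are kept at scale $\tau$ as $s$ varies.

\begin{proposition}\label{prop:exp}
Let $2<p<3$.
There is $C_*=C_*(n,\kappa)$ such that every operator $Z$ on $\cH$ with $\|Z\|_{\Sp_1}\le e^{-C_*\tau}$ satisfies
\begin{equation}\label{eq:up}
\log|\det(I+\cF\cT+Z)|\le\re\Phi_a(\tau)+C\,\Xi_p(a)+C .
\end{equation}
The last term may be omitted when $Z=0$.
If moreover $\|(I+\cF\cT+Z)^{-1}\|\le e^{C'\tau}$ for some $C'\ge1$, then
\begin{equation}\label{eq:low}
\log|\det(I+\cF\cT+Z)|\ge\re\Phi_a(\tau)-C\,\Xi_p(a)-CC'\tau\big(1+\Xi_3(a)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The traces.}
For a bounded operator $Q$ on $\cH$ and $\rho\in\{0,\tau a\}$,
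\[
\Tr(Y_\rho QX_\rho)=(2\pi)^{-n}\int\beta_\rho(\xi)^2\,\langle QJ_\rho e_{i\xi},J_{-\rho}e_{-i\xi}\rangle\,d\xi .
\]
By \eqref{eq:m} and \eqref{eq:mp}, this has modulus at most $C\tau^n\|Q\|_{L^\infty\to L^1}$.
We apply this bound to the operator
\[
Q=N_\rho-M+M'\Gamma_\rho M'=M\Gamma_\rho N_\rho\Gamma_\rho M-(M-M')\Gamma_\rho M-M'\Gamma_\rho(M-M'),
\]
where we used \eqref{eq:N}.
By \eqref{eq:Nfac}, $\|N_\rho\|_{L^3\to L^{3/2}}\le C\|\eps\|_3$.
H\"older's inequality and the bounds for $\Gamma_\rho$ on $L^3$ and $L^{3/2}$ now give $\|Q\|_{L^\infty\to L^1}\le C\|\eps\|_3^3$.
After conjugation by $e_\rho$, we obtain
\[
\Tr K_\rho-\tfrac12\Tr A_\rho^2=\Tr\big(\cB_\rho(M-M'\Gamma_0M')\big)-\tfrac12\Tr(\cB_\rho M')^2+O\big(\tau^n\|\eps\|_3^3\big).
\]
Subtract the case $\rho=0$ from the case $\rho=\tau a$.
Since $\cB_{\tau a}=\cB_0+\cF$ and $\Gamma_0+\cB_0=\cG$, the result is
\begin{equation}\label{eq:tr}
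\big(\Tr K_{\tau a}-\tfrac12\Tr A_{\tau a}^2\big)-\big(\Tr K_0-\tfrac12\Tr A_0^2\big)=\Phi_a(\tau)+O\big(\tau^n\|\eps\|_3^3\big).
\end{equation}

\emph{Step 2. The perturbation.}
Let $\rho=\tau a$, $U=e_\rho X_\rho$ and $V=Y_\rho e_{-\rho}N_0$.
Then $\|U\|+\|V\|\le e^{C\tau}$ and $VU=K_\rho$.
With $Z'=Z(I+\cB_0N_0)$, identity \eqref{eq:fact} gives
\[
P:=(I+\cF\cT+Z)(I+\cB_0N_0)=I+Z'+UV .
\]
Choose $C_*$ so large that $\|Z'\|_{\Sp_1}\le1/2$ and that $\widetilde K=V(I+Z')^{-1}U$ satisfies $\|\widetilde K-K_\rho\|_{\Sp_1}\le1$.
Computing $\det P$ in two ways yields
\[
\det(I+\cF\cT+Z)\det(I+K_0)=\det(I+Z')\det(I+\widetilde K).
\]
Together with \eqref{eq:tr}, Lemma~\ref{lem:zero} and $\|\eps\|_3^3\le C\|\eps\|_p^p$, this shows that
\[
\log|\det(I+\cF\cT+Z)|=\re\Phi_a(\tau)+\mathfrak r(\widetilde K,A_\rho)+O\big(1+\tau^n\|\eps\|_p^p\big).
\]
The upper bound in Lemma~\ref{lem:det} and \eqref{eq:KA} prove \eqref{eq:up}.
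The additive constants come only from $Z$.

Under the additional hypothesis, $\|P^{-1}\|\le e^{CC'\tau}$.
Hence $(I+\widetilde K)^{-1}=I-VP^{-1}U$ also has norm at most $e^{CC'\tau}$.
Apply the lower bound in Lemma~\ref{lem:det} with exponent $3$, for which $\mathfrak e\le C(1+\Xi_3(a))$ by \eqref{eq:KA}.
This proves \eqref{eq:low}.
\end{proof}

\section{Averaged determinant estimates}\label{sec:av}

\subsection{Spherical averages of the main term and the error}
Choose $a$ uniformly on $\mathbb S^{n-1}$ and then $b$ according to $\sigma_a$.
We write $\E_{a,b}$ and $\mathbb P$ for the joint mean and probability.
For $k\ne0$,
\begin{equation}\label{eq:q}
d_{sa}(k+sb)=|k|\,(|k|+2sz),\qquad z=(b-ia)\cdot k/|k| .
\end{equation}
As in \cite[Section~4.2]{CJLT1}, the point $z$ is distributed like the first two coordinates of a uniform point of $\mathbb S^{n-1}$.
Its density on the unit disk is $\frac{n-2}{2\pi}(1-|z|^2)^{(n-4)/2}$, which is at most $C(1-|z|)^{-1/2}$.
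Thus $z$ is rotation invariant, and for all $z_0\in\mathbb C$ and $t>0$,
\begin{equation}\label{eq:z}
\mathbb P(|z|>t)=(1-t^2)_+^{(n-2)/2},\qquad\mathbb P(|z-z_0|\le t)\le Ct^{3/2}.
\end{equation}

In the next lemma, all frequencies of $h$ above $2\tau$ cancel from the quadratic term, and what remains has a sign.

\begin{lemma}\label{lem:quad}
We have $\E_a\Phi_a(\tau)=-S_h(\tau)+O\big(\tau^n\|\eps\|_3^3\big)$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:Phi}, using \eqref{eq:F} and $\cG+\cF_s=[G_{sa}]$.
With $\zeta=s(a+ib)$,
\begin{equation}\label{eq:dPhi}
\Phi_a'(s)=-c_ns^{n-3}\int\big\langle(M-M'[G_{sa}]M')Je_\zeta,Je_{-\zeta}\big\rangle\,d\sigma_a(b).
\end{equation}
Since $\zeta\cdot\zeta=0$,
\begin{equation}\label{eq:born1}
\langle MJe_\zeta,Je_{-\zeta}\rangle=\int e^{2g}|\nabla\ell|^2=\|\nabla\ell\|_2^2+O\big(\tau^2\|\eps\|_3^3\big).
\end{equation}
For the same reason, $J^tM'Je_{\pm\zeta}=f_\pm e_{\pm\zeta}$ with $f_\pm=\Delta\ell\mp2\zeta\cdot\nabla g$.

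The operator $e_{-\zeta}G_{sa}e_\zeta$ has symbol $1/q$, where
\[
q(k)=d_{sa}(k+sb)=|k|^2-2i\zeta\cdot k .
\]
As $h=\ell+g$ and these functions are real,
\[
\widehat f_+(k)=q(k)\,\widehat g(k)-|k|^2\widehat h(k),\qquad
\widehat f_-(-k)=q(k)\,\overline{\widehat g(k)}-|k|^2\,\overline{\widehat h(k)} .
\]
Therefore
\begin{equation}\label{eq:born2}
\big\langle M'[G_{sa}]M'Je_\zeta,Je_{-\zeta}\big\rangle=\int\Big(q|\widehat g|^2-2|k|^2\re\big(\widehat g\,\overline{\widehat h}\big)+\frac{|k|^4|\widehat h|^2}{q}\Big)dk .
\end{equation}

The integrand equals $\widehat f_+(k)\widehat f_-(-k)/q$, so it is bounded by $C\tau^2(|\widehat g|^2+|\widehat F|^2)|k|^2/|q|$.
Moreover, $\E_{a,b}(|k|^2/|q|)\le C$.
For $|k|\ge4s$ this follows from $|q|\ge|k|^2/2$, and for $|k|<4s$ it follows from \eqref{eq:q} and \eqref{eq:z}.
We may thus average \eqref{eq:born2} under the integral sign.

Clearly $\E_{a,b}\,q=|k|^2$.
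The mean of $|k|/(|k|+2sz)$ over the circle $|z|=t$ equals $1$ if $2st<|k|$ and $0$ if $2st>|k|$.
Hence
\[
\E_{a,b}\frac{|k|^2}{q}=1-w_s(k),\qquad w_s(k)=\Big(1-\frac{|k|^2}{4s^2}\Big)_+^{(n-2)/2}.
\]
The averaged integrand in \eqref{eq:born2} is therefore $|k|^2|\widehat h-\widehat g|^2-w_s|k|^2|\widehat h|^2$.
Its first term integrates to $\|\nabla\ell\|_2^2$ and cancels the main term of \eqref{eq:born1}.
We are left with
\[
\E_a\Phi_a'(s)=-c_ns^{n-3}\Big(\int w_s|k|^2|\widehat h|^2\,dk+O\big(\tau^2\|\eps\|_3^3\big)\Big).
\]
Since $\Phi_a(0)=0$, integration over $0\le s\le\tau$ finishes the proof.
\end{proof}

The error terms are controlled by the following estimate, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:schatten}
For $2\le p\le3$ we have $\E_a\,\Xi_p(a)\le C\tau^n\omega_p(h,1/\tau)^p$.
\end{lemma}

Averaging \eqref{eq:up} with $Z=0$ gives the inequality of Szeg\H{o} type announced in the introduction:
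\begin{equation}\label{eq:szego}
\E_a\log|\cD_h(a,\tau)|\le-S_h(\tau)+C\tau^n\omega_p(h,1/\tau)^p,\qquad2<p<3 .
\end{equation}

\subsection{From equal determinants to the comparison inequality}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Fix $a$.
Apply Lemma~\ref{lem:Z} with $\eta=e^{-C''\tau}$, where $C''=C''(n,\kappa)$ is so large that $\|Z\|_{\Sp_1}\le e^{-C_*\tau}$.
Then \eqref{eq:low} holds for $h_1$ with $C'=C'(n,\kappa)$, and \eqref{eq:up} holds for $h_2$.
Their left sides are equal, so
\[
\re\Phi_{a,1}(\tau)\le\re\Phi_{a,2}(\tau)+C\,\Xi_{p,1}(a)+C\,\Xi_{p,2}(a)+C\tau\big(1+\Xi_{3,1}(a)\big).
\]
This inequality no longer involves $Z$.
Average it over $a$, and apply Lemmas~\ref{lem:quad} and~\ref{lem:schatten}.
The errors in Lemma~\ref{lem:quad} are admissible, because $\|\eps_j\|_3^3\le C\omega_p(h_j,1/\tau)^p$ by \eqref{eq:eps}.
\end{proof}

\section{Recovery of regularity and uniqueness}\label{sec:end}

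\subsection{Recovery of one derivative}

\begin{proposition}\label{prop:reg}
There is $s_0=s_0(n,\kappa)\in[1/2,1)$ with the following property.
Let $h_1,h_2$ satisfy \eqref{eq:model}, let $h_1\in W^{1,3}(\R^n)$, and let $h_2$ satisfy \textup{(a)}, \textup{(b)} or \textup{(c)} on $\R^n$.
Then $h_2\in H^1(\R^n)$.
\end{proposition}

\begin{proof}
\emph{Step 1. The differential inequality.}
Define
\[
E(\tau)=\tau^{-2}\int_{|k|\le\tau}|k|^2|\widehat h_2|^2\,dk,\qquad
\Theta(\tau)=\int\min\{1,|k|^2/\tau^2\}\,|\widehat h_2|^2\,dk .
\]
The function $\Theta$ decreases to zero, and
\[
-\tau\Theta'(\tau)=2E(\tau),\qquad\omega_2(h_2,1/\tau)^2\le4\Theta(\tau).
\]
If $h_2\in H^s$ with $s\le1$, then $\Theta(\tau)=O(\tau^{-2s})$.
By monotone convergence, it suffices to prove that $\Theta(\tau)=O(\tau^{-2})$.

Since $h_1\in W^{1,3}$ has compact support, $\omega_q(h_1,t)=O(t)$ for $2\le q\le3$.
Proposition~\ref{prop:comp}, \eqref{eq:S} and $n\ge3$ therefore give, for $2<p<3$,
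\begin{equation}\label{eq:key}
E(\tau)\le C_1\tau^{-2}+C\,\omega_p(h_2,1/\tau)^p .
\end{equation}
Here $C_1$ depends on $h_1$, whereas $C$ depends only on $n$, $\kappa$ and $p$.
In particular,
\begin{equation}\label{eq:ode}
-\tau\Theta'(\tau)\le2C_1\tau^{-2}+C\,\omega_\infty(h_2,1/\tau)^{p-2}\,\Theta(\tau).
\end{equation}

We shall use the following observation.
Suppose that, for some $0<\sigma<2$,
\begin{equation}\label{eq:crit}
-\tau\Theta'\le2C_1\tau^{-2}+\sigma\Theta\quad\text{for large }\tau,\qquad\tau^\sigma\Theta(\tau)\to0 .
\end{equation}
Then $-(\tau^\sigma\Theta)'\le2C_1\tau^{\sigma-3}$.
Integrating from $\tau$ to infinity gives $\Theta(\tau)\le\frac{2C_1}{2-\sigma}\tau^{-2}$ for large $\tau$.

\emph{Step 2. Continuous conductivities.}
In case (a) we may assume $s\le1$, and we take $p=5/2$.
Since $\omega_\infty(h_2,1/\tau)\to0$, inequality \eqref{eq:ode} gives \eqref{eq:crit} with $\sigma=s$.

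In case (b), choose $p<3$ with $\vartheta(p-2)>1$.
Divide \eqref{eq:ode} by $\tau$, integrate, and use that $\Theta$ is decreasing:
\[
\Theta(\tau)\le C_1\tau^{-2}+C_{h_2}\,\Theta(\tau)\int_\tau^\infty\frac{dt}{t(\log t)^{\vartheta(p-2)}} .
\]
For large $\tau$ the last term can be absorbed into the left side.

\emph{Step 3. Bounded conductivities.}
In case (c) we may again assume $s\le1$, and we take $p=5/2$.
Fix a radial $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ on $B_1$.
Put $u=\psi(D/\tau)h_2$ and $v=h_2-u$.
Then
\[
\|\nabla u\|_\infty\le C\tau,\quad\|\nabla u\|_2^2\le4\tau^2\Theta(\tau),\quad\|v\|_\infty\le C,\quad\|v\|_2^2\le\Theta(\tau)-E(\tau).
\]
For $\lambda\ge1$ it follows that
\[
\omega_p\big(h_2,1/(\lambda\tau)\big)^p\le C\lambda^{-p}\Theta(\tau)+C\big(\Theta(\tau)-E(\tau)\big).
\]
Apply \eqref{eq:key} at the scale $\lambda\tau$, and use $E(\tau)\le\lambda^2E(\lambda\tau)$. At the scale $\tau$, this gives
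\[
E\le C_1\tau^{-2}+C\lambda^{-1/2}\Theta+C\lambda^2(\Theta-E).
\]
Fix $\lambda=\lambda(n,\kappa)$ with $C\lambda^{-1/2}\le1/2$, and put $C_2=C\lambda^2$.
Then
\[
E\le C_1\tau^{-2}+s_0\Theta,\qquad s_0:=\frac{C_2+1/2}{C_2+1}\in[1/2,1).
\]
If $s>s_0$, condition \eqref{eq:crit} holds with $\sigma=2s_0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend the logarithms by Lemma~\ref{lem:ext}.
Proposition~\ref{prop:reg} gives $h_2\in H^1(\R^n)$.
Since $h_2$ is bounded, $\gamma_2\in W^{1,2}(\Omega)$.
Also $\gamma_1\in W^{1,3}(\Omega)\subset W^{1,2}(\Omega)$, so Theorem~\ref{thm:H1} gives $\gamma_1=\gamma_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (i) is the case $\gamma_1=1$ of Theorem~\ref{thm:main}.
It can also be obtained without Theorem~\ref{thm:H1}.
Indeed, Lemma~\ref{lem:ext} then gives $h_1=0$, so $\cD_{h_2}=1$.
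By \eqref{eq:szego}, inequality \eqref{eq:key} holds with $C_1=0$.
Hence $\Theta(\tau)=0$ for large $\tau$, and $h_2=0$.

For (ii), let $\mathcal K_m$ be the set of functions $\gamma'\ge1/m$ with $\|\gamma'\|_{C^{0,1/m}(\overline\Omega)}\le m$.
It is compact in $C(\overline\Omega)$, and every H\"older conductivity lies in $\mathcal K_m$ for all large $m$.
Let $\mathcal N_m$ be the set of $\gamma\in\mathcal X_\alpha$ for which some $\gamma'\in\mathcal K_m$ satisfies $\Lambda_{\gamma'}=\Lambda_\gamma$ and $\|\gamma-\gamma'\|_\infty\ge1/m$.
The Dirichlet-to-Neumann map is continuous under uniform convergence, so $\mathcal N_m$ is closed.
The set in (ii) is the complement of $\bigcup_m\mathcal N_m$, and is therefore a $G_\delta$.
By Theorem~\ref{thm:main} it contains every smooth conductivity, so it is dense.
\end{proof}

\appendix
\section{Proof of the averaged Schatten estimate}\label{app}

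\begin{proof}[Proof of Lemma~\ref{lem:schatten}]
By \eqref{eq:eps}, only $\E_a\|A_{\tau a}\|_{\Sp_p}^p$ has to be estimated.

\emph{Step 1. Reduction to scalar potentials.}
For $\rho=\tau a$,
\[
J_{-\rho}^tM'J_\rho=-(\nabla+\rho)\cdot2g(\nabla+\rho)+\Delta\ell .
\]
By \eqref{eq:m}, $A_\rho$ is thus a finite sum of operators $m_\rho(D)Vm_\rho(D)$, composed on both sides with uniformly bounded Fourier multipliers.
Here $V=g$ or $V=\tau^{-2}\Delta\ell$.
The support of $h$ plays no further role, so a dilation reduces us to $\tau=1$.
Write $\omega=\omega_p(h,1)$.

With $\psi$ as in the proof of Proposition~\ref{prop:reg}, let $P_1=1-\psi(D)$, and let $P_\nu=\psi(D/(2\nu))-\psi(D/\nu)$ for dyadic $\nu\le1/2$.
Then $V=\sum_\nu P_\nu V$ in $L^p$, and
\begin{equation}\label{eq:LP}
\|P_\nu V\|_p\le C\nu\omega .
\end{equation}
For $\nu=1$, this follows from $\|g\|_p+\|\Delta\ell\|_p\le C\omega$.
For $\nu\le1/2$, it follows from Bernstein's inequality and the formulas
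\[
\Delta\ell=\dv F,\qquad g=-\frac12\int\varphi(y)\big(h(\cdot+y)-2h+h(\cdot-y)\big)\,dy .
\]
In the second formula, one of the two differences supplies the factor $\nu$ and the other supplies $\omega$.

For dyadic $\delta\le1/2$, let $T_\delta=\{|d_a|\le\delta\}$ and $m^\delta=m_a\mathbf 1_{T_\delta\setminus T_{\delta/2}}$.
Let $m^1=m_a\mathbf 1_{\R^n\setminus T_{1/2}}$.
For a function $W$, set
\[
I_{\delta,\delta'}(W)=\big(\E_a\|m^\delta(D)\,W\,m^{\delta'}(D)\|_{\Sp_p}^p\big)^{1/p}.
\]
We claim that
\begin{equation}\label{eq:block}
I_{\delta,\delta'}(V)\le C\delta^{1/6}\omega\qquad\text{for }\delta\le\delta'\le1 .
\end{equation}
The blocks with $\delta>\delta'$ are adjoints of these, because $V$ is real.
Since $\sum_{\delta\le\delta'\le1}\delta^{1/6}<\infty$, the claim implies the lemma.

If $\delta'=1$, the multiplier $m^{\delta'}$ is bounded.
Also $\|m^\delta\|_p\le C\delta^{2/p-1/2}\le C\delta^{1/6}$, so \eqref{eq:block} follows from \eqref{eq:KSS}.
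Assume from now on that $\delta\le\delta'\le1/2$.

\emph{Step 2. Averaged intersections of tubes.}
A point of $T_\delta$ has the form $\xi=ta+\varrho b$, where $b$ is a unit vector in $a^\perp$ and $|t|+|\varrho-1|\le C\delta$.
If $\xi+k\in T_{\delta'}$, then $|k|\le3$ and hence $|d_a(b+k)|\le C\delta'$.
By \eqref{eq:q}, this confines $z$ to a disk of radius $C\delta'/|k|$.
Integrating in $t$ and $\varrho$ and using \eqref{eq:z}, we get
\[
\E_a|T_\delta\cap(T_{\delta'}-k)|\le C\delta^2(\delta'/|k|)^{3/2}.
\]

\emph{Step 3. Interpolation.}
Suppose that $\widehat W$ vanishes for $|k|\le\nu/2$.
The Fourier kernel of $m^\delta(D)Wm^{\delta'}(D)$ is $(2\pi)^{-n/2}m^\delta(\xi)\widehat W(\xi-\xi')m^{\delta'}(\xi')$.
Step~2 therefore gives
\[
\big(\E_a\|m^\delta(D)Wm^{\delta'}(D)\|_{\Sp_2}^2\big)^{1/2}\le C\delta^{1/2}\delta'^{1/4}\nu^{-3/4}\|W\|_2 .
\]
For every $a$ and every bounded $W$, the operator norm is at most $C(\delta\delta')^{-1/2}\|W\|_\infty$.

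Apply both bounds to $W=(1-\psi(2D/\nu))f$, and interpolate by the complex method between $f\in L^2$ and $f\in L^\infty$.
For $f=P_\nu V$ we have $W=f$.
With $\theta=2/p\in[2/3,1]$, the result is
\[
I_{\delta,\delta'}(P_\nu V)\le C\delta^{\theta-1/2}\,\delta'^{\,3\theta/4-1/2}\,\nu^{-3\theta/4}\|P_\nu V\|_p\le C\delta^{1/6}\nu^{1/4}\omega ,
\]
where the last step uses \eqref{eq:LP}.
Summation over $\nu$ proves \eqref{eq:block}.
\end{proof}

\end{document}
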